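\documentclass{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\mE}{\mathbb E}
\newcommand{\mP}{\mathbb P}
\newcommand{\cA}{\mathcal A}
\newcommand{\cC}{\mathcal C}
\newcommand{\cN}{\mathcal N}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{condition}[theorem]{Condition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title{\Large\bf Ergodicity for 2D Navier--Stokes equations with finite-mode L\'evy noise of any rank: a symmetry criterion}
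\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine all finite-dimensional spaces $E$ of trigonometric polynomials for which the 2D Navier--Stokes equations on the torus, forced in the directions of $E$, satisfy H\"ormander's condition. It holds if and only if $E$ has no Euclidean symmetry besides periodicity and is not contained in an eigenspace of the Laplacian. For these $E$ we prove uniqueness of the invariant measure and mixing at every viscosity. The noise may be a Brownian motion or, for instance, any symmetric square integrable L\'evy process with infinite activity in all directions of $E$. Its L\'evy measure need not have a density. In particular, one scalar process multiplying $\cos x_1+2\cos x_2+\sin(x_1+x_2)$ is enough. If $E$ has symmetries and is not contained in an eigenspace, uniqueness and mixing hold among the flows with these symmetries. The proof combines Newton polygons, a rigidity argument and semiclassical measures with a coupling that shifts the jump times.
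\end{abstract}

\section{Introduction and Main results}

\subsection{Introduction}

A fluid that is stirred randomly at a few large scales is expected to forget its initial state, because the nonlinearity carries the randomness to all other scales. A basic question is how degenerate the stirring may be.

For the 2D Navier--Stokes equations on the torus, Hairer and Mattingly \cite{HM06} considered independent Brownian motions acting on the sine and the cosine of each wave vector in a finite set. They proved uniqueness of the invariant measure at every viscosity, provided that these vectors generate $\Z^2$ and do not all have the same length. Four directions suffice. Densities were obtained in \cite{MP}, exponential mixing in \cite{HM08}, and a general theory under a bracket condition in \cite{HM11}. Bounded noise was treated in \cite{KNS}. Peng, Zhai and Zhang \cite{PZZ} proved uniqueness for a pure jump noise of infinite activity in the same directions; see also \cite{LL}. Their noise is a subordinated Brownian motion whose subordinator has an exponential moment. For noise localised in space we refer to \cite{LXZ}, and to \cite{Zh}, where 33 specially constructed directions are used.

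The known criteria on the torus, like the controllability results of \cite{AS}, use that the range of the noise is spanned by individual Fourier modes. The brackets can then be computed one mode at a time. This is no longer possible for a noise such as $g(x)\beta_t$, with a fixed profile $g$ and one scalar process $\beta$. To our knowledge, no criterion was available for a general range, and no noise of rank one that excites the nonlinearity was known to give ergodicity at all viscosities. This paper gives a necessary and sufficient condition for hypoellipticity that covers every range consisting of trigonometric polynomials, and derives ergodicity from it.

We work on $\T^2=\R^2/2\pi\Z^2$ with the vorticity equation
\begin{equation}\label{NS}
 \mathrm dw_t=F(w_t)\dd t+\mathrm dL_t,\qquad F(w)=\nu\Delta w-\{\Delta^{-1}w,w\},
\end{equation}
where $\nu>0$, $\{a,b\}=\partial_1a\,\partial_2b-\partial_2a\,\partial_1b$, and $L$ is a L\'evy process. Here is a special case of the results. The general statements are Theorems \ref{main} and \ref{iff}.

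\medskip
\emph{Let $g$ be a trigonometric polynomial of mean zero that is not an eigenfunction of $\Delta$, and suppose that the only Euclidean motions preserving its velocity field are the translations by $2\pi\Z^2$. Let $\beta$ be a real Brownian motion, or a real symmetric square integrable L\'evy process with infinite L\'evy measure. Then for $L_t=g\beta_t$ and every $\nu>0$, equation \eqref{NS} has a unique invariant measure, and the law of every solution converges to it.}
\medskip

The proof has two parts.

\begin{itemize}
\item The main part concerns the algebra that the Euler nonlinearity generates from the range of the noise. We do not compute its elements. By counting leading exponents, as in the theory of Newton--Okounkov bodies \cite{KK}, we show that it contains a positive proportion of all trigonometric polynomials. The starting point is a theorem of Elgindi, Hu and \v Sver\'ak \cite{EHS}. We then prove that, generically, two points of phase space that the algebra does not separate are related by a symmetry of the noise. Finally we apply the Stone--Weierstrass theorem to a semiclassical measure of the algebra, in the spirit of \cite{Ge,Ta}. This shows that the Reynolds stresses of its high frequency elements detect every symmetric flow.

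\item The probabilistic part uses no density of the L\'evy measure. As in \cite{NS,Ku}, we differentiate with respect to jump times. The density of these times is exploited as in \cite[Section 3]{PZZ}, here for polynomials of any degree. To pass from a dense range to a contraction we use the compactness of the linearised flow. This idea comes from \cite{KNS}; see \cite{LLL} for a version on Wiener space.
\end{itemize}

\subsection{Main results}

Let $H$ be the space of real functions in $L^2(\T^2)$ with mean zero, with scalar product $\la\cdot,\cdot\ra$ and norm $\|\cdot\|$. Let $E\ne\{0\}$ be a finite-dimensional subspace of $H$ consisting of trigonometric polynomials, and let $\mathcal Z(E)\subset\Z^2$ be the set of wave vectors occurring in its elements.

A Euclidean motion $\gamma(x)=Rx+b$ of the plane, $R\in O(2)$, acts on vorticities by $\gamma^*w=(\det R)\,w\circ\gamma$. Put
\[
 \Gamma=\{\gamma:\gamma^*e=e\text{ for all }e\in E\},\qquad
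 H_\Gamma=\{w\in H:\gamma^*w=w\text{ for all }\gamma\in\Gamma\}.
\]
We say that $E$ \emph{has no symmetry} if $\Gamma$ consists of the translations by $2\pi\Z^2$. In that case $H_\Gamma=H$.

\begin{condition}\label{geo}
The set $\mathcal Z(E)$ lies neither on a circle centred at the origin nor on a line through the origin.
\end{condition}

\begin{condition}\label{noise}
$L$ is an $E$-valued L\'evy process such that
\begin{itemize}
\item[(i)] for every nonzero $e\in E$, the process $\la L,e\ra$ has a Brownian part or an infinite L\'evy measure;
\item[(ii)] $\mE\|L_1\|^2<\infty$;
\item[(iii)] $\mP(\sup_{t\le1}\|L_t\|<\eps)>0$ for every $\eps>0$.
\end{itemize}
\end{condition}

\begin{remark}
Every symmetric $L$ satisfies (iii). Indeed, with positive probability there are no jumps above a given size, the smaller jumps form a martingale of small variance, and the Brownian part is small with positive probability. The noises of \cite{HM06} and \cite{PZZ} satisfy both conditions and have moments of all orders. Purely atomic L\'evy measures are allowed.
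\end{remark}

Write $F(w)=\nu\Delta w+\frac12B(w,w)$, where
\[
 B(a,b)=-\{\Delta^{-1}a,b\}-\{\Delta^{-1}b,a\}.
\]
Let $\cC$ be the smallest linear space that contains $E$ and is closed under $B$. H\"ormander's condition for \eqref{NS}, in the form used in \cite{HM11}, is the density of $\cC$ in $H$.

Let $P_t(w,\cdot)$ be the transition probabilities of \eqref{NS} and put $V(w)=1+\|w\|$. For a signed measure $\mu$, let $\|\mu\|_*$ be the supremum of $\int f\dd\mu$ over the $1$-Lipschitz functions $f$ with $|f|\le1$. The main theorem rests on three propositions. The first is used to prove the second.

\begin{proposition}\label{alg}
Assume Condition \ref{geo}. Let $\xi\in H_\Gamma$ be of class $C^3$ and real analytic outside at most one point of $\T^2$. If $\la\xi,B(a,b)\ra=0$ for all $a,b\in\cC$, then $\xi=0$.
\end{proposition}

\begin{proposition}\label{coupling}
Assume Conditions \ref{geo} and \ref{noise}. For small $\eta>0$ and $w'\in H_\Gamma$ with $\|w'\|\le\eta$, there are two Markov chains $(w_n)$, $(w'_n)$ with kernel $P_1$ for a common filtration, starting from $0$ and $w'$, and a stopping time $\tau\ge1$, such that
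\[
 \|w_n-w'_n\|\le\sqrt\eta\,e^{-n}\ \text{ for }n<\tau,\qquad
 \mP(\tau<\infty)\le\eps(\eta),\qquad \mP(\tau=n)\le q_n .
\]
Here $\eps(\eta)\to0$ as $\eta\to0$, and $q_n$ does not depend on $\eta$ or $w'$. If $L_1$ has moments of all orders, then $q_n=O(n^{-p})$ for every $p$. If $L$ is continuous, then $q_n$ decays exponentially.
\end{proposition}

\begin{proposition}[Weak irreducibility]\label{irred}
Assume Condition \ref{noise} and let $\eta>0$. For two solutions starting from $w,w'$ and driven by the same noise, let $\sigma$ be the first integer time at which both have norm at most $\eta$. There are $c_0,C>0$, independent of $w,w'$, such that $\mE e^{c_0\sigma}\le C(V(w)+V(w'))$.
\end{proposition}

\begin{theorem}\label{main}
Assume Conditions \ref{geo} and \ref{noise}, and let $\nu>0$. Then \eqref{NS} has exactly one invariant probability measure $\mu$ on $H_\Gamma$. Moreover, for every $w\in H_\Gamma$:
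\begin{itemize}
\item[(1)] $\|P_t(w,\cdot)-\mu\|_*\to0$ as $t\to\infty$;
\item[(2)] if $L_1$ has moments of all orders, then $\|P_t(w,\cdot)-\mu\|_*\le C_pV(w)(1+t)^{-p}$ for every $p$;
\item[(3)] if $L$ is continuous, then $\|P_t(w,\cdot)-\mu\|_*\le CV(w)e^{-ct}$ for some $c>0$.
\end{itemize}
The image of $\mu$ under any continuous linear surjection $H_\Gamma\to\R^m$ has a density.
\end{theorem}

\begin{proof}
By Lemmas \ref{det} and \ref{moments} below and the Krylov--Bogolyubov argument, there is an invariant measure $\mu$ on $H_\Gamma$ with $\int V\dd\mu<\infty$. For $w,w'\in H_\Gamma$ put
\[
 d_n(w,w')=\|P_n(w,\cdot)-P_n(w',\cdot)\|_*,\qquad a_n=\sup_{\|w'\|\le\eta}d_n(0,w').
\]
The strong Markov property at $\sigma$ and at $\tau$ gives
\begin{align}
 d_n(w,w')&\le2\mP(\sigma>n)+2\mE[a_{n-\sigma};\sigma\le n],\label{ren1}\\
 a_n&\le\sqrt\eta\,e^{-n}+\sup_{\|w'\|\le\eta}\mE[d_{n-\tau}(w_\tau,w'_\tau);\tau\le n].\label{ren2}
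\end{align}
By \eqref{ren2}, $a_n\le\sqrt\eta+2\eps(\eta)$. Since $\eta$ is arbitrary, \eqref{ren1} shows that $d_n\to0$ uniformly on bounded sets. This proves uniqueness, and also (1) at integer times.

Let $r(t)=(1+t)^p$ in case (2), and let $r(t)=e^t$, $p=1$ in case (3). In both cases $r(s+t)\le r(s)r(t)$ and $r(t)\le e^{pt}$. The chains of Proposition \ref{coupling} have bounded second moments. Hence
\[
 \mE\big[r(c_1\tau)(V(w_\tau)+V(w'_\tau));\tau<\infty\big]
 \le C\sum_{k\ge1}r(c_1k)\min(q_k,\eps(\eta))^{1/2}\le\tfrac14,
\]
if first $c_1$ and then $\eta$ are chosen small. By Proposition \ref{irred} and Jensen's inequality, there is a positive $c\le\min(c_1,1/p)$ with $\mE r(c\sigma)\le V(w)+V(w')$. Put $A_N=\max_{n\le N}r(cn)a_n$. Then \eqref{ren1} gives
\[
 r(cn)\,d_n(w,w')\le2(1+A_N)(V(w)+V(w')),\qquad n\le N.
\]
Inserting this in \eqref{ren2}, we get $A_N\le1+\frac12(1+A_N)$, so $A_N\le3$ for all $N$. Integration in $w'$ against $\mu$ gives (2) and (3) at integer times.

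For other times, use $P_{n+s}=P_sP_n$ and $\sup_{s\le1}P_sV\le CV$. The last assertion follows from Corollary \ref{ac}.
\end{proof}

\begin{theorem}\label{iff}
Assume Condition \ref{noise}. The following are equivalent.
\begin{itemize}
\item[(a)] $E$ has no symmetry and is not contained in an eigenspace of $\Delta$.
\item[(b)] $\cC$ is dense in $H$.
\item[(c)] For every $\nu>0$ there is a unique invariant measure on $H$, and all its finite-dimensional marginals have densities.
\item[(d)] For some $\nu>0$, no proper closed linear subspace of $H$ carries an invariant measure.
\end{itemize}
\end{theorem}

\begin{proof}
If $\mathcal Z(E)$ lies on a line, then $\Gamma$ contains a line of translations. So (a) implies Condition \ref{geo}, and Theorem \ref{main} gives (c). Clearly (c) implies (d). That (a) implies (b) is proved in Appendix \ref{dense}.

If (a) fails, then $E$ lies in an eigenspace, or in a space of parallel shear flows, or in a space $H_\Gamma\ne H$. Each of these is invariant under \eqref{NS}, contains $\cC$, and carries an invariant measure. So (b) and (d) fail.
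\end{proof}

\begin{remark}
Let $g=\cos x_1+2\cos x_2+\sin(x_1+x_2)$. The linear part of a symmetry of $g$ preserves the lengths of wave vectors and the moduli of coefficients, so it is $\pm I$. The two cosines force $b\in2\pi\Z^2$, and the sine excludes $-I$. Thus $E=\R g$ satisfies (a). Three waves are needed in rank one, since a sum of two nonparallel waves is even about some point.
\end{remark}

\begin{remark}
The exclusion of circles in Condition \ref{geo} is necessary. Liu, Liu and Shi \cite[Theorem A]{LLS} show that independent Brownian motions on the modes $|k|=R>1$ give at least two invariant measures for small $\nu$, and for $R^2=5$ the span of these modes has no symmetry. If $\mathcal Z(E)$ lies on a line, the equation is linear on $H_\Gamma$ and trivially mixing there.

We do not treat compound Poisson noise, or invariant measures outside $H_\Gamma$. For noise with jumps we do not obtain an exponential rate.
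\end{remark}

The paper is organised as follows. Section \ref{prelim} collects estimates and defines the derivatives with respect to the noise. Proposition \ref{alg} is proved in Section \ref{algebra}. Section \ref{malliavin} deduces that these derivatives span a dense subspace. Propositions \ref{coupling} and \ref{irred} are proved in Sections \ref{scoupling} and \ref{sirred}. The Appendix completes the proof of Theorem \ref{iff}.

\section{Preliminaries}\label{prelim}

\subsection{Notations}

We write $\|\cdot\|_s$ for the norm of the mean-zero Sobolev space $H^s$, and $|D|=(-\Delta)^{1/2}$. For $k,l\in\R^2$ put $k^\perp=(-k_2,k_1)$ and $k\times l=k^\perp\cdot l$. The \emph{spectrum} of a trigonometric polynomial is the set of its wave vectors, and its \emph{degree} is their maximal length. The letters $c,C$ denote positive constants that may depend on $\nu$, $E$ and the law of $L$. The L\'evy measure of $L$ is $\nu_L$, the covariance of its Brownian part is $\Sigma$, and $E_0\subset E$ is the range of $\Sigma$.

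\subsection{A priori estimates on the solutions}

The solution of \eqref{NS} is $w=v+\ell$, where $\ell$ is the path of $L$ and
\begin{equation}\label{veq}
 \partial_tv=F(v+\ell),\qquad v_0=w_0 .
\end{equation}
Let $J_{s,t}$ be the propagator of $\partial_th=DF(w_t)h=\nu\Delta h+B(w_t,h)$. For $\xi\in H$, the function $\varrho_t=J_{t,1}^*\xi$ solves
\begin{equation}\label{adj}
 -\partial_t\varrho=DF(w_t)^*\varrho=\nu\Delta\varrho+\{\Delta^{-1}w_t,\varrho\}-\Delta^{-1}\{w_t,\varrho\},\qquad\varrho_1=\xi .
\end{equation}
The next lemma lists the standard deterministic facts that we need.

\begin{lemma}\label{det}
\begin{itemize}
\item[(1)] For $(w_0,\ell)\in H\times L^4(0,1;E)$, equation \eqref{veq} has a unique solution in $C([0,1];H)\cap L^2(0,1;H^1)$, and it is a $C^1$ function of $(w_0,\ell)$. The derivative of $v_1$ in the direction $(h,m)$ is
\begin{equation}\label{deriv}
 J_{0,1}h+\int_0^1J_{s,1}DF(w_s)m_s\dd s .
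\end{equation}
The operator $J_{0,1}$ is compact, and $J_{s,1}h$ is continuous in $(s,h,w_0,\ell)$.
\item[(2)] Two solutions with the same $\ell$ satisfy
\[
 \|w_t-w'_t\|\le\|w_0-w'_0\|\exp\Big(C_0\int_0^t\|w_s\|_1^2\dd s\Big).
\]
\item[(3)] Let $\ell$ be bounded. For $0<t_0\le t\le1$, the norm $\|v_t\|_s$ is bounded in terms of $s$, $t_0$, $\|w_0\|$ and $\sup\|\ell\|$. On $(0,1)$, the functions $v$ and $\varrho$ are locally Lipschitz with values in every $H^s$, and $\varrho_t$ is real analytic in $x$.
\item[(4)] Under Condition \ref{geo}, if $w_0\in H_\Gamma$, then $w_t\in H_\Gamma$, and $J_{s,t}$ and $J_{s,t}^*$ preserve $H_\Gamma$.
\end{itemize}
\end{lemma}

\begin{proof}
Existence, uniqueness and smoothing follow from the usual energy estimates; see \cite[Chapter 2]{KS}. The bound $\|B(a,b)\|_{-1}\le C(\|a\|_1\|b\|+\|a\|\|b\|_1)$ allows one to apply the implicit function theorem in $L^2(0,1;H^1)\cap H^1(0,1;H^{-1})$, which gives the $C^1$ dependence. For (2), use $|\la\{\Delta^{-1}h,w\},h\ra|\le C\|h\|_1\|w\|_1\|h\|$ with $h=w'-w$.

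Analyticity is obtained as in \cite{FT}. The norms $\|e^{r|D|}\cdot\|_2$ are algebra norms, uniformly in $r\ge0$, and $B$ loses one derivative. So the $H^2$ energy estimate for $e^{(t-s)|D|}v_t$ closes on an interval $[s,s+\delta]$, with $\delta$ depending only on $\|v_s\|_2$ and $\sup\|\ell\|$. The same estimate then applies to the linear equation \eqref{adj}.

For (4), the translations in $\Gamma$ form a lattice $\Lambda\supset2\pi\Z^2$, which $\Gamma$ normalises. So $\Gamma$ acts on $\Lambda$-periodic functions. The action commutes with $\Delta$ and preserves $\{\cdot,\cdot\}$, and (4) follows from uniqueness.
\end{proof}

\begin{lemma}\label{moments}
Assume Condition \ref{noise}(ii), and put $Y_t=\int_0^t\|w_s\|_1^2\dd s$. Then
\[
 \mE\|w_t\|^2\le e^{-\nu t}\|w_0\|^2+C,\qquad \nu\,\mE Y_t\le\|w_0\|^2+Ct .
\]
For $w_0=0$ there is a constant $K_0$ such that almost surely $Y_n\le K_0n$ for all large $n$. Moreover, $\mP(Y_n>K_0n)$ is $O(n^{-p})$ for every $p$ if $L_1$ has all moments, and $O(e^{-cn})$ if $L$ is continuous.
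\end{lemma}

\begin{proof}
Write $L_t=bt+M_t$ with a martingale $M$, and put $Z_t=\int_0^t\la w_{s-},\mathrm dM_s\ra$. By It\^o's formula,
\[
 \mathrm d\|w_t\|^2=\big(-2\nu\|w_t\|_1^2+2\la w_t,b\ra\big)\dd t+2\dd Z_t+\mathrm d[M]_t .
\]
This gives the two bounds in expectation. For $w_0=0$ it also gives
\[
 \nu Y_t\le Ct+2Z_t+[M]_t,\qquad \la Z\ra_t\le CY_t .
\]
By the strong laws of large numbers, $[M]_t/t$ converges to a constant and $Z_t=o(\la Z\ra_t)+O(1)$ almost surely. This gives $K_0$.

If $L_1$ has all moments, It\^o's formula for $\|w_t\|^p$ shows that $\sup_t\mE\|w_t\|^p<\infty$. Burkholder's inequality then gives $\mE|Z_n|^p+\mE|[M]_n-\mE[M]_n|^p\le C_pn^{p/2}$. If $L$ is continuous, then $[M]$ is deterministic, and the exponential martingale inequality gives $\mP(2Z_n>\frac\nu2Y_n+n)\le e^{-cn}$. Both tail bounds follow after increasing $K_0$.
\end{proof}

\subsection{Elements of Malliavin calculus}

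We realise $(L_t)_{t\le1}$ as follows. The sizes of its jumps form a Poisson point process $\zeta$ with intensity $\nu_L$. Given $\zeta$, their times are independent and uniform on $(0,1)$. The Brownian part is $\sum_j\gamma_j\int_0^t\phi_j(s)\dd s$, where $(\phi_j)$ is the image under $\Sigma^{1/2}$ of an orthonormal basis of $L^2(0,1;E_0)$. Each standard Gaussian variable $\gamma_j$ is a smooth increasing function of a uniform variable.

List all these uniform variables as $y=(y_1,y_2,\dots)$, adding idle ones if necessary. They are independent of each other and of $\zeta$, and the path $L$ is a function of $\omega=(\zeta,y)\in\Omega$. A change of finitely many $y_j$ alters only finitely many terms of the L\'evy--It\^o series. Let $\Phi(w,\omega)$ be the solution at time $1$ starting from $w$. By Lemma \ref{det}(1), it is continuous in $(w,y_1,\dots,y_n)$.

A map $f$ is \emph{strictly differentiable} at $u$ if $f(u')-f(u'')=Df(u)(u'-u'')+o(\|u'-u''\|)$ as $u',u''\to u$.

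\begin{lemma}\label{strict}
If the jump times of $\omega$ are distinct, then for all $w$ and $n$ the map $\Phi$ is strictly differentiable at $(w,\omega)$ in the variables $(w,y_1,\dots,y_n)$. We have $D_w\Phi=J_{0,1}$. If $y_j$ corresponds to $\gamma_i$, then $\partial_{y_j}\Phi$ is a positive multiple of $\int_0^1J_{s,1}\phi_i(s)\dd s$. If $y_j$ is a jump time $t$, then
\begin{equation}\label{jumpder}
 \partial_{y_j}\Phi=-J_{t,1}\big(F(w_t)-F(w_{t-})\big).
\end{equation}
\end{lemma}

\begin{proof}
We change one variable at a time. By Lemma \ref{det}(1), the partial derivatives in $w$ and in the Gaussian variables exist and are continuous. Their form follows from \eqref{deriv} and an integration by parts.

Consider a jump of size $z$ at time $t$. At a nearby point, move it from $t'$ to $t''>t'$. This subtracts $z1_{[t',t'')}$ from the path. By \eqref{deriv}, the difference quotient of $\Phi$ equals
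\[
 -\int_0^1\frac1{t''-t'}\int_{t'}^{t''}J^\theta_{s,1}DF(w^\theta_s)z\dd s\dd\theta ,
\]
where $w^\theta$ and $J^\theta$ correspond to the path with $\theta z1_{[t',t'')}$ subtracted. Let all arguments tend to the given point. The path without this jump is continuous at $t$. So by Lemma \ref{det}(1),(3), $w_s^\theta\to w_t-\theta z$ in $H^1$, uniformly in $\theta$ and $s\in[t',t'')$. The limit of the quotient is $-J_{t,1}\int_0^1DF(w_t-\theta z)z\dd\theta$, which is \eqref{jumpder}.
\end{proof}

\section{Proof of Proposition \ref{alg}}\label{algebra}

In this section we assume Condition \ref{geo} and work with stream functions. Put
\[
 N(\psi,\varphi)=\{\psi,\Delta\varphi\}+\{\varphi,\Delta\psi\},\qquad \psi\star\varphi=\Delta^{-1}N(\psi,\varphi).
\]
The space $\cA=\Delta^{-1}\cC$ is closed under $\star$, and its elements are fixed by $\Gamma$. For $e_k=e^{ik\cdot x}$ we have
\begin{equation}\label{star}
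 e_k\star e_l=-(k\times l)\,\frac{|l|^2-|k|^2}{|k+l|^2}\,e_{k+l},
\end{equation}
with the value $0$ if $k+l=0$. Let $\cA_n$ be the space of elements of $\cA$ of degree at most $n$.

\subsection{The size of $\cA$}

Call $x\in\T^2$ \emph{regular} if the functionals $\psi\mapsto\partial^\alpha\psi(x)$, over all multi-indices $\alpha$, are linearly independent on $\cA$. At a regular point, every finite jet is the jet of an element of $\cA$. Also, infinitely many linearly independent combinations of these functionals cannot all vanish on a subspace of finite codimension in $\cA$.

\begin{lemma}\label{size}
We have $\dim\cA_n\ge cn^2$ for large $n$, and almost every point is regular.
\end{lemma}

\begin{proof}
By \cite[Theorem 5.1]{EHS}, a real solution of the Euler equation on $\T^2$ that is supported on finitely many Fourier modes has its spectrum on a circle centred at the origin or on a line through the origin. Choose $g\in\Delta^{-1}E$ with spectrum $\mathcal Z(E)$. If $\cA$ were finite-dimensional, the solution of $\dot\psi=-\frac12\psi\star\psi$ in $\cA$ starting from $g$ would contradict this theorem. So $\dim\cA=\infty$.

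Let $u\in\R^2$ have irrational slope. The \emph{leading exponent} of $\psi\ne0$ is the point $k$ of its spectrum that maximises $u\cdot k$. Let $S_u$ be the set of leading exponents of elements of $\cA$. It is infinite, since $\dim\cA\le2\#S_u$.

\emph{Claim. For some $u$, the set $S_u$ contains two nonparallel vectors.}

Suppose not. We use an edge argument similar to the first step in the proof of \cite[Theorem 5.1]{EHS}. Let $\Pi_\psi$ be the convex hull of the spectrum of $\psi$. The polygon $\Pi=\Pi_g$ contains the origin in its interior. For nonzero $\psi\in\cA$, the quotient of the support functions of $\Pi_\psi$ and $\Pi$ is continuous. In directions of irrational slope it is the ratio of two parallel vertices, so it takes finitely many values there. Hence it is constant, and $\Pi_\psi=\alpha\Pi$ for some $\alpha>0$.

If $\Pi_\psi=\alpha\Pi$ and $\Pi_\varphi=\beta\Pi$, then the spectrum of $\psi\star\varphi$ lies in $(\alpha+\beta)\Pi$, and by \eqref{star} it misses the vertices. Its convex hull is empty or a multiple of $\Pi$. So it misses the whole boundary of $(\alpha+\beta)\Pi$.

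Let $p_0,\dots,p_r$ be the consecutive points of the spectrum of $\psi$ on an edge of $\Pi_\psi$. Only the pair $\{p_0,p_1\}$ contributes to the coefficient of $\psi\star\psi$ at $p_0+p_1$. Therefore $|p_0|=|p_1|$, and likewise $|p_{r-1}|=|p_r|$. For collinear points this forces $r=1$.

Since $S_u$ is infinite, there is $\psi\in\cA$ with $\Pi_\psi=\alpha\Pi$ and $\alpha\ne1$. Let $p,q$ be the ends of an edge of $\Pi$. Only the pair $(p,\alpha q)$ contributes to the coefficient of $g\star\psi$ at the boundary point $p+\alpha q$. As $|p|=|q|\ne|\alpha q|$, this coefficient is not zero. This contradiction proves the claim.

Fix such a $u$. Since $S_u$ is infinite, it contains nonparallel vectors $k,l$ of different lengths. By \eqref{star}, the sum of two nonparallel elements of $S_u$ of different lengths is in $S_u$. So $k+l\in S_u$. To any $ak+bl\in S_u$ with $a,b\ge1$ we can add at least one of $k$ and $l$, and we can add either one when $a+b$ is large. Hence $S_u$ contains a set
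\[
 Q=\{k_0+ak+bl:\ a,b=0,1,2,\dots\}.
\]
The exponent $k_0+ak+bl$ is attained by an element of degree at most $C(1+a+b)$. Elements with distinct leading exponents are linearly independent, so $\dim\cA_n\ge cn^2$.

No nonzero polynomial vanishes on $Q$. So for each $r$ there are $k_j\in Q$ such that the matrix $(k_j^\alpha)_{j,\,|\alpha|\le r}$ is square and invertible. Let $\psi_j\in\cA$ have leading exponent $k_j$. The trigonometric polynomial $\det(\partial^\alpha\psi_j)$ has a nonzero coefficient at $\sum_jk_j$. Hence it is nonzero almost everywhere.
\end{proof}

\subsection{Rigidity}

The vector field $X_\psi=\{\psi,\cdot\}$ has the symbol
\[
 s_\psi(x,p)=\nabla\psi(x)\times p,\qquad(x,p)\in\T^2\times\R^2 .
\]
Call two points of $\T^2\times\R^2$ \emph{equivalent} if every $s_\psi$, $\psi\in\cA$, takes the same value at both. If $\gamma\in\Gamma$ has linear part $R$, then $(x,p)$ and $(\gamma x,Rp)$ are equivalent. The next lemma is a converse.

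\begin{lemma}\label{rigid}
There is a set $\mathcal O\subset\T^2\times\R^2$ of full measure in which any two equivalent points have the form $(x,p)$ and $(\gamma x,Rp)$ with $\gamma\in\Gamma$.
\end{lemma}

\begin{proof}
\emph{Step 1: reduction to a local diffeomorphism.}
Let $\mathcal O_0$ be the set of $(x,p)$ with $x$ regular and $p\ne0$. Since $2$-jets at $x$ are arbitrary, the differentials $\mathrm ds_\psi$ span the cotangent space at each point of $\mathcal O_0$.

Let $z,z'\in\mathcal O_0$ be equivalent. A generic choice of four functions $s_\psi$ gives local coordinates at both points. Matching these coordinates defines an analytic diffeomorphism $\chi:U\to U'$, where $U\ni z$ is a product of discs and $U'\ni z'$. All equivalent pairs in $U\times U'$ lie on the graph of $\chi$.

Countably many sets $U\times U'$ cover all equivalent pairs in $\mathcal O_0$. For each of them, by analyticity, either
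\begin{equation}\label{chi}
 s_\psi\circ\chi=s_\psi\quad\text{on }U\text{ for all }\psi\in\cA,
\end{equation}
or the points of $U$ at which these identities hold form a null set. We obtain $\mathcal O$ by removing these null sets from $\mathcal O_0$. It remains to show that \eqref{chi} implies $\chi(x,p)=(\gamma x,Rp)$ for some $\gamma\in\Gamma$. By analyticity we may shrink $U$ when doing so.

\emph{Step 2: $\chi$ covers a map of the base.}
Write $\chi=(x',p')$ and suppose that $x'$ depends on $p$. Since $\chi$ is a diffeomorphism, we can find $(x,p)\in U$ and $q\in\R^2$ such that the curve $x'(t)=x'(x,p+tq)$ starts at a regular point with nonzero velocity.

Let $\psi\in\cA$ have vanishing first and second derivatives at $x$. Then $\mathrm ds_\psi=0$ at $(x,p+tq)$. By \eqref{chi}, $\mathrm ds_\psi=0$ at the image points as well, and so $\nabla\psi(x'(t))=0$ for small $t$. Thus the functionals
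\[
 \psi\mapsto\frac{\mathrm d^j}{\mathrm dt^j}\Big|_{t=0}\partial_1\psi(x'(t)),\qquad j\ge0,
\]
vanish on a subspace of codimension at most $5$. They have distinct orders $j+1$, which contradicts the regularity of $x'(0)$. Hence $x'=T(x)$, and $T$ is a local diffeomorphism.

\emph{Step 3: $T$ multiplies stream functions by a constant.}
After shrinking $U$, two elements of $\cA$ have independent gradients at all the points $T(x)$. Then \eqref{chi} shows that $p'$ is linear in $p$. It follows that $\nabla\psi=M(x)\nabla(\psi\circ T)$ for an analytic matrix $M$ independent of $\psi$.

Take the curl of this identity. The $2$-jet of $\psi\circ T$ is arbitrary at almost every point. The second order terms show that $M$ is scalar, and then the first order terms show that it is constant. So for some constant $\lambda\ne0$,
\begin{equation}\label{lambda}
 \psi\circ T=\lambda\psi+\mathrm{const}(\psi),\qquad\psi\in\cA .
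\end{equation}

\emph{Step 4: $T$ is a similarity.}
Define $\Delta'$ by $\Delta'(f\circ T)=(\Delta f)\circ T$. Its principal part is given by the quadratic form $\mathsf g(p)=|(DT^{\mathsf T})^{-1}p|^2$. Let $N'$ be defined like $N$, with $\Delta'$ in place of $\Delta$.

For $f=\psi\star\varphi$ we have $\Delta f=N(\psi,\varphi)$. Compose this with $T$ and apply \eqref{lambda} to $f$, $\psi$ and $\varphi$. We obtain a second equation for $f$:
\[
 \Delta'f=\theta N'(\psi,\varphi),\qquad\theta=\lambda/\det DT .
\]
To eliminate $f$, we use Ore's argument to find nonzero differential operators $D_1,D_2$ with analytic coefficients such that $D_1\Delta=D_2\Delta'$. Over the field of quotients of analytic functions, the pairs of operators of order at most $4$ form a space of dimension $30$, and the operators of order at most $6$ form a space of dimension $28$. So $(D_1,D_2)\mapsto D_1\Delta-D_2\Delta'$ has a kernel, and we clear denominators. Then
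\[
 D_1N(\psi,\varphi)=D_2\big(\theta N'(\psi,\varphi)\big),\qquad\psi,\varphi\in\cA .
\]

At a regular point the jets of $\psi$ and $\varphi$ are arbitrary, so we can compare the terms of highest total order. Let $d_1,d_2$ be the principal symbols of $D_1,D_2$. They are nonzero polynomials at almost every $x$, and for all $p,k,l\in\R^2$,
\begin{gather*}
 d_1(p)|p|^2=d_2(p)\mathsf g(p),\\
 d_1(k+l)(k\times l)(|l|^2-|k|^2)=\theta\,d_2(k+l)(k\times l)(\mathsf g(l)-\mathsf g(k)).
\end{gather*}
Therefore
\[
 \mathsf g(k+l)\,(|l|^2-|k|^2)=\theta\,|k+l|^2\,(\mathsf g(l)-\mathsf g(k)).
\]
Taking $k=0$ gives $\theta=1$. Taking $|k|=|l|$ shows that $\mathsf g$ is a multiple of $|\cdot|^2$. So $T$ is holomorphic or antiholomorphic, with constant Jacobian $\lambda$. Hence $T$ is an affine similarity.

\emph{Step 5: $T\in\Gamma$.}
By analyticity, \eqref{lambda} now holds on all of $\R^2$. So $DT^{\mathsf T}$ permutes the finite spectrum of each $\psi\in\cA$, and the similarity $T$ is a Euclidean motion with $\det DT=\lambda$. The constants in \eqref{lambda} vanish, since all the functions have mean zero. Thus $T\in\Gamma$. Finally \eqref{chi} determines $p'$, so $p'=DT\,p$.
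\end{proof}

\subsection{A semiclassical measure}

Put $h=1/n$ and let $(\psi_j)$ be a real orthonormal basis of $\cA_n$ in $L^2$. We use symbols $b(x,p)=\sum_\alpha b_\alpha(x)p^\alpha$ that are polynomial in $p$ with Lipschitz coefficients, and put $\mathrm{Op}_h(b)=\sum_\alpha b_\alpha(x)(-ih\partial)^\alpha$.

\begin{lemma}\label{measure}
There is a bounded function $m\ge0$ on $\T^2\times\R^2$, with compact support and $\int m>0$, such that along a subsequence of $n$, for all such symbols,
\[
 h^2\sum_j\la\mathrm{Op}_h(b)\psi_j,\psi_j\ra\to\int b\,m\dd x\dd p .
\]
\end{lemma}

\begin{proof}
Fix a real $\phi\in C_c^\infty(\R^2)$ with $\int\phi^2=1$. Put $\phi_x(y)=h^{-1/2}\phi((y-x)/\sqrt h)$ and
\[
 m_n(x,p)=(2\pi)^{-2}\sum_j\Big|\int_{\R^2}\psi_j(y)\phi_x(y)e^{-ip\cdot y/h}\dd y\Big|^2 .
\]
For large $n$, Bessel's inequality gives $m_n\le(2\pi)^{-2}$. By Plancherel's theorem,
\begin{align*}
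 \int b\,m_n&=h^2\sum_{j,\alpha}\int_{\T^2}b_\alpha(x)\big\la(-ih\partial)^\alpha(\phi_x\psi_j),\phi_x\psi_j\big\ra\dd x\\
 &=h^2\sum_j\la\mathrm{Op}_h(b)\psi_j,\psi_j\ra+O(\sqrt h).
\end{align*}
For the second equality we used the Leibniz rule, together with $\|(h\partial)^\alpha\psi_j\|\le1$ and $h^2\dim\cA_n\le C$.

Taking $b=|p|^{2r}$ gives $\limsup_n\int|p|^{2r}m_n\le C$, with $C$ independent of $r$. So any weak-$*$ limit $m$ of $m_n$ in $L^\infty$ is supported in $|p|\le1$, and $\int b\,m_n\to\int b\,m$ along the corresponding subsequence. Taking $b=1$ and using Lemma \ref{size}, we get $\int m>0$.
\end{proof}

\subsection{Proof of Proposition \ref{alg} (conclusion)}

The identity
\[
 N(\psi,\varphi)=2\partial_1\partial_2(\partial_1\psi\,\partial_1\varphi-\partial_2\psi\,\partial_2\varphi)
 +(\partial_2^2-\partial_1^2)(\partial_1\psi\,\partial_2\varphi+\partial_2\psi\,\partial_1\varphi)
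\]
turns the hypothesis on $\xi$ into
\begin{equation}\label{stress}
 \int S\nabla\varphi\cdot\nabla\psi\dd x=0\quad(\psi,\varphi\in\cA),\qquad
 S=\begin{pmatrix}2\xi_{12}&\xi_{22}-\xi_{11}\\ \xi_{22}-\xi_{11}&-2\xi_{12}\end{pmatrix},
\end{equation}
where $\xi_{ij}=\partial_i\partial_j\xi$. Put
\[
 a(x,p)=S(x)p\cdot p=2D^2\xi(x)(p,p^\perp).
\]
Since $\xi\in H_\Gamma$ and $(Rp)^\perp=(\det R)Rp^\perp$, we have $a(\gamma x,Rp)=a(x,p)$ for $\gamma\in\Gamma$. By Lemma \ref{rigid}, $a$ takes the same value at equivalent points of $\mathcal O$.

For fixed $f\in\cA$, formula \eqref{star} shows that $\psi\mapsto f\star\psi-X_f\psi$ is bounded on $H$. Fix $r\ge0$ and $f_1,\dots,f_r\in\cA$. Then, uniformly in $j$,
\[
 \varphi_j:=h^rf_1\star(f_2\star\cdots(f_r\star\psi_j))=h^rX_{f_1}\cdots X_{f_r}\psi_j+O(h)\quad\text{in }L^2 .
\]
All terms here have degree at most $n+O(1)$. Since $\varphi_j\in\cA$, \eqref{stress} gives
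\[
 0=h^2\int S\nabla\varphi_j\cdot\nabla\psi_j\dd x
 =i^r\la\mathrm{Op}_h(a\,s_{f_1}\cdots s_{f_r})\psi_j,\psi_j\ra+O(h).
\]
Summing over $j$ and applying Lemma \ref{measure}, we obtain
\begin{equation}\label{mom}
 \int a\,s_{f_1}\cdots s_{f_r}\,m\dd x\dd p=0 .
\end{equation}

Let $s:\T^2\times\R^2\to\R^{\mathbb N}$ have the components $s_f$, where $f$ runs through a basis of $\cA$. By \eqref{mom} and the Stone--Weierstrass theorem, the compactly supported measures $a^+m$ and $a^-m$ have the same image under $s$.

Let $K\subset\mathcal O\cap\{a>0\}$ be compact. Then $a>0$ on $\mathcal O\cap s^{-1}(s(K))$, so
\[
 \int_Ka^+m\le\int_{s^{-1}(s(K))}a^+m=\int_{s^{-1}(s(K))}a^-m=0 .
\]
Hence $a^+m=0$, and then $a^-m=0$, almost everywhere. As $\int m>0$, the matrix $S$ vanishes on a subset of $\T^2$ of positive measure. By analyticity it vanishes identically. This means that $k_1k_2\hat\xi(k)=(k_1^2-k_2^2)\hat\xi(k)=0$ for all $k$, so $\xi=0$. \qed

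\section{The non-degeneracy of the Malliavin derivative}\label{malliavin}

In this section and the next, Conditions \ref{geo} and \ref{noise} are in force.

Call a function $G(t,z)$ on $(0,1)\times E$ \emph{admissible} if it is a polynomial in $z$ whose coefficients are locally Lipschitz in $t$. We write $\partial_eG$ for its derivative in $z$ in the direction $e$. Given a path of $L$, call an admissible $G$ \emph{flat} if $t\mapsto G(t,L_t)$ is continuous and $\partial_eG(t,L_t)=0$ for all $t$ and all $e\in E_0$.

\begin{lemma}\label{rough}
For almost every path of $L$, the following hold for all admissible $G$.
\begin{itemize}
\item[(1)] If $G(t,L_t)=0$ for all $t$, then $G$ is flat.
\item[(2)] If $G$ is flat, then $G(t,z)$ does not depend on $z$.
\end{itemize}
\end{lemma}

\begin{proof}
(1) As $h\downarrow0$, $L_h/\sqrt h$ converges in law to a Gaussian vector with support $E_0$. By Blumenthal's zero--one law, almost surely, for every rational $t$, every $e\in E_0$ is a limit point of $(L_{t+h}-L_t)/\sqrt h$ as $h\downarrow0$. Divide the identity $G(t+h,L_{t+h})-G(t,L_t)=0$ by $\sqrt h$ and pass to the limit. We get $\partial_eG(t,L_t)=0$ for rational $t$, and then for all $t$ by right continuity.

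(2) We first construct deterministic subspaces $E_0\subset E_1\subset\dots\subset E$. Suppose that $E_j\ne E$, and let $\pi_j$ be the orthogonal projection of $E$ with kernel $E_j$. Condition \ref{noise}(i) gives $\nu_L(E\setminus E_j)=\infty$. So the image of $\nu_L$ under $z\mapsto\pi_jz/\|\pi_jz\|$ is an infinite measure on a sphere. By compactness, there is a point $e_{j+1}$ all of whose neighbourhoods have infinite mass. Put $E_{j+1}=E_j+\R e_{j+1}$. Almost surely, for every $j$, every time interval contains jumps $z$ with $\pi_jz/\|\pi_jz\|$ arbitrarily close to $e_{j+1}$.

We show by induction on $j$ that $\partial_eG(t,L_t)=0$ for all flat $G$, all $t$ and all $e\in E_j$. For $j=0$ this is the definition. Assume it for $j$. By (1), $\partial_eG$ is again flat for $e\in E_j$. So the derivatives of $G$ of all orders along $E_j$ vanish at $(t,L_t)$, that is,
\begin{equation}\label{const}
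 G(t,L_t+e)=G(t,L_t),\qquad e\in E_j .
\end{equation}
If $E_j=E$, this proves (2). Otherwise fix $t$, and choose jump times $t_i\downarrow t$ with sizes $z_i$ such that $\pi_jz_i/\|\pi_jz_i\|\to e_{j+1}$. By right continuity, $z_i\to0$ and $L_{t_i-}\to L_t$. Flatness and \eqref{const} give
\[
 G(t_i,L_{t_i-})=G(t_i,L_{t_i})=G(t_i,L_{t_i-}+\pi_jz_i).
\]
Dividing the difference by $\|\pi_jz_i\|$ and passing to the limit, we get $\partial_{e_{j+1}}G(t,L_t)=0$.
\end{proof}

\begin{proposition}\label{range}
For almost every $\omega$ and all $w\in H_\Gamma$, the vectors $\partial_{y_j}\Phi(w,\omega)$, $j\ge1$, span a dense subspace of $H_\Gamma$.
\end{proposition}

\begin{proof}
Let $\xi\in H_\Gamma$ be orthogonal to these vectors, and put $\varrho_t=J_{t,1}^*\xi$ and $v=w-L$. By a \emph{field} we mean a continuous polynomial map of $H\cap C^\infty$ into itself. The bracket of two fields is $[P,Q]=DQ\,P-DP\,Q$. For any field $P$, the function
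\[
 G_P(t,z)=\la\varrho_t,P(v_t+z)\ra
\]
is admissible by Lemma \ref{det}(3). Let $\cN$ be the space of fields $P$ with $\la\varrho_t,P(w_t)\ra=0$ for all $t\in(0,1)$.

If $P\in\cN$, then $G_P$ vanishes identically by Lemma \ref{rough}. Differentiating in $z$ shows that $[e,P]\in\cN$ for $e\in E$. Now take the right derivative in $t$, use \eqref{veq} and \eqref{adj}, and set $z=L_t$. This shows that $[F,P]\in\cN$. By the Jacobi identity, $\cN$ is stable under brackets with the whole Lie algebra generated by $F$ and $E$. This Lie algebra contains the constant fields of $\cC$, because $[b,[a,F]]=B(a,b)$.

Next we check that $G_F$ is flat. By \eqref{jumpder}, $G_F(t,L_t)$ has no jumps. Orthogonality to the Gaussian derivatives gives $\la\varrho_t,e\ra=0$ for all $t$ and all $e\in E_0$. Differentiating in $t$, we get $\partial_eG_F(t,L_t)=\la\varrho_t,DF(w_t)e\ra=0$. So $G_F$ is flat, and Lemma \ref{rough} gives $[e,F]\in\cN$ for all $e\in E$.

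Thus the space $\cC'=\{a\in\cC:[a,F]\in\cN\}$ contains $E$. If $a\in\cC'$ and $b\in\cC$, then $B(a,b)=[b,[a,F]]\in\cN$, and hence $B(a,b)\in\cC'$. Therefore $\cC'=\cC$, and $\la\varrho_t,B(a,b)\ra=0$ for all $a,b\in\cC$ and $0<t<1$.

By Lemma \ref{det}, $\varrho_t$ is real analytic and belongs to $H_\Gamma$. Proposition \ref{alg} gives $\varrho_t=0$. Letting $t\to1$, we get $\xi=0$.
\end{proof}

\begin{corollary}\label{ac}
For every $w\in H_\Gamma$ and every continuous linear surjection $\pi:H_\Gamma\to\R^m$, the law of $\pi\Phi(w,\cdot)$ has a density.
\end{corollary}

\begin{proof}
Almost surely there is a set $I$ of $m$ indices such that $(\pi\partial_{y_j}\Phi)_{j\in I}$ is a basis of $\R^m$. Fix $I$ and all the other variables. By Lemma \ref{strict}, the map $(y_j)_{j\in I}\mapsto\pi\Phi$ is bi-Lipschitz near almost every point at which these vectors form a basis. So the preimage of a null set meets the set of such points in a null set. Apply Fubini's theorem and sum over $I$.
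\end{proof}

\section{Proof of Proposition \ref{coupling}}\label{scoupling}

\subsection{The choice of the shift}

\begin{lemma}\label{step}
Let $K\subset H_\Gamma$ be compact and $\theta\in(0,1)$. There are $\delta,C>0$ and events $\Omega_w$, $w\in K$, of probability at least $1/2$, with the following property. For $w'\in H_\Gamma$ with $\|w'-w\|\le\delta$ there is a measure preserving map $\Theta_{w,w'}:\Omega\to\Omega$, equal to the identity outside $\Omega_w$, such that
\[
 \mP\big(\omega\in\Omega_w:\ \|\Phi(w',\Theta_{w,w'}\omega)-\Phi(w,\omega)\|>\theta\|w'-w\|\big)\le C\|w'-w\| .
\]
The events and the maps depend measurably on $w$ and $w'$.
\end{lemma}

\begin{proof}
By compactness it is enough to treat $w,w'$ in a small ball around a given $w_*\in K$. Put $\bar y=(y_1,\dots,y_n)$, and let $(A_{n,i})_{i\ge1}$ be a dense sequence of bounded linear maps $H_\Gamma\to\R^n$.

At $(w_*,\omega)$, the orthogonal projections $Q_n$ onto the range of $D_{\bar y}\Phi$ converge strongly to the identity of $H_\Gamma$, by Proposition \ref{range}. Since $J_{0,1}$ is compact, $\|(1-Q_n)J_{0,1}\|\to0$ on $H_\Gamma$. So we can fix $n$ such that, with probability at least $3/4$,
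\begin{equation}\label{lin}
 \|J_{0,1}+D_{\bar y}\Phi\,A_{n,i}\|<\theta/2\quad\text{for some }i .
\end{equation}

Divide $(0,1)^n$ into open dyadic cubes of side $2^{-k}$, and fix all variables of $\omega$ other than $\bar y$. Call a cube \emph{good} if some $A=A_{n,i}$ with $i\le k$ satisfies
\begin{equation}\label{good}
 \|\Phi(w',\bar y+A(w'-w))-\Phi(w,\bar y)\|\le\theta\|w'-w\|
\end{equation}
whenever $w,w'$ lie in the open ball of radius $2^{-k}$ around $w_*$ and both $\bar y$ and $\bar y+A(w'-w)$ lie in the cube. By continuity this can be checked on a countable set, so goodness is a measurable property.

By Lemma \ref{strict}, almost every $\omega$ satisfying \eqref{lin} lies in a good cube for all large $k$. Fix $k$ such that the union of the good cubes has probability at least $1/2$, and let $\Omega_w$ be this union.

On a good cube take the first $A$ satisfying \eqref{good}, and let $\Theta_{w,w'}$ translate $\bar y$ by $A(w'-w)$, modulo the side of the cube in each coordinate. This preserves Lebesgue measure on the cube, and hence preserves $\mP$. Inequality \eqref{good} applies unless $\bar y+A(w'-w)$ leaves the cube, which has probability at most $C\|w'-w\|$.
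\end{proof}

\subsection{The control of the distance}

Let $w_t$ be the solution starting from $0$. Realise its noise on the successive unit intervals by independent samples $\omega_0,\omega_1,\ldots\in\Omega$, so that $w_{j+1}=\Phi(w_j,\omega_j)$. Let $Y_n$ and $K_0$ be as in Lemma \ref{moments}, and choose $R$ with $\mP(\sup_{t\le1}\|L_t\|\le R)>3/4$. Suppose that
\begin{equation}\label{calm}
 \int_j^{j+1}\|w_s\|_1^2\dd s\le4K_0,\qquad\sup_{j\le s\le j+1}\|L_s-L_j\|\le R .
\end{equation}
Then $\|w_s\|^2\le8K_0$ for some $s\in[j,j+\frac12]$. By Lemma \ref{det}(3), $w_{j+1}$ belongs to a fixed compact set $K=\{w\in H_\Gamma:\|w\|_1\le R'\}$.

Choose $\theta$ with $C_0K_0+\frac18\log\theta\le-1$, and apply Lemma \ref{step} to $K$ and $\theta$. Let $I_j$ be the indicator of the event $\{w_j\in K,\ \omega_j\in\Omega_{w_j}\}$, and put
\[
 X_n=e^{C_0Y_n}\,\theta^{I_0+\dots+I_{n-1}} .
\]

If $Y_n\le K_0n$, the first inequality in \eqref{calm} holds for at least $3n/4$ of the indices $j<n$. So does the second, outside an event of probability $Ce^{-cn}$. Since also $w_0\in K$, we then have $w_j\in K$ for at least $n/2$ of the indices $j<n$. At each of them, $I_j=1$ with conditional probability at least $1/2$. By Azuma's inequality, $I_0+\dots+I_{n-1}\ge n/8$ outside a further event of probability $e^{-cn}$. Hence
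\begin{equation}\label{Xn}
 \mP(X_n>e^{-n})\le\mP(Y_n>K_0n)+Ce^{-cn},\qquad\sup_ne^nX_n<\infty\ \text{ a.s.}
\end{equation}
The second statement uses Lemma \ref{moments} and the Borel--Cantelli lemma.

Now let $\sqrt\eta\le\min(1,\delta)$ and $\|w'_0\|\le\eta$. Put $D_j=\|w_j-w'_j\|$ and
\[
 w'_{j+1}=\begin{cases}\Phi(w'_j,\Theta_{w_j,w'_j}\omega_j)&\text{if }w_j\in K\text{ and }D_j\le\delta,\\ \Phi(w'_j,\omega_j)&\text{otherwise.}\end{cases}
\]
Both sequences are Markov chains with kernel $P_1$ for the filtration generated by the $\omega_j$. Say that step $j$ \emph{fails} if $I_j=1$ and $D_{j+1}>\theta D_j$. Let $\tau$ be the first $n\ge1$ such that step $n-1$ fails or $e^nX_n>\eta^{-1/2}$.

If $I_j=0$, the two chains use the same noise at step $j$, and Lemma \ref{det}(2) applies. Therefore
\[
 D_n\le\eta X_n\le\sqrt\eta\,e^{-n},\qquad n<\tau .
\]
By Lemma \ref{step}, the probability that $\tau>j$ and step $j$ fails is at most $C\sqrt\eta\,e^{-j}$. So
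\begin{align*}
 \mP(\tau<\infty)&\le\mP\big(\sup_ne^nX_n>\eta^{-1/2}\big)+C\sqrt\eta=:\eps(\eta),\\
 \mP(\tau=n)&\le\mP(X_n>e^{-n})+Ce^{-n}=:q_n .
\end{align*}
The sequence $X_n$ depends on neither $\eta$ nor $w'_0$. The stated properties of $\eps(\eta)$ and $q_n$ follow from \eqref{Xn} and Lemma \ref{moments}. \qed

\section{Proof of weak irreducibility}\label{sirred}

We use the usual argument with a quiet period of the noise, as in \cite[Section 5]{PZZ}. Suppose that $\|L_t\|\le\eps\le1$ on $[0,T]$. Then $v=w-L$ satisfies
\begin{align*}
 \frac12\frac{\mathrm d}{\mathrm dt}\|v\|^2&=-\nu\|v\|_1^2+\nu\la\Delta L,v\ra-\la\{\Delta^{-1}(v+L),L\},v\ra\\
 &\le-\nu\|v\|^2+C\eps\|v\|(1+\|v\|).
\end{align*}
For small $\eps$ this gives $\|w_T\|\le e^{-\nu T/2}\|w_0\|+C\eps$. By Condition \ref{noise}(iii) and the independence of increments, the event considered has positive probability.

Let $U_t=V(w_t)+V(w'_t)$. By Lemma \ref{moments}, there is $C_1$ such that $\mE U_T\le\frac12U_0+C_1$ for all large $T$. By the previous paragraph, we can fix such an integer $T$, and $p>0$, so that $\mP(\sigma\le T)\ge p$ whenever $U_0\le8C_1$. With $A=2C_1/p$ we obtain
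\[
 \mE[U_T+A;\sigma>T]\le\tfrac12U_0+C_1+A\big(1-p1_{\{U_0\le8C_1\}}\big)\le\lambda(U_0+A)
\]
for a constant $\lambda<1$. Iterating, $\mP(\sigma>kT)\le\lambda^k(U_0+A)$. This proves Proposition \ref{irred}. \qed

\appendix

\section{Proof of H\"ormander's condition}\label{dense}

We prove that (a) implies (b) in Theorem \ref{iff}. Now $H_\Gamma=H$. For $f\in\cA$, the operator
\[
 M_fh=N(f,\Delta^{-1}h)=X_fh+\{\Delta^{-1}h,\Delta f\}
\]
preserves $\cC$. So its transpose $M_f^*\xi=-\{f,\xi\}+\Delta^{-1}\{\Delta f,\xi\}$ preserves the space of mean-zero distributions that annihilate $\cC$.

\emph{Step 1: the gradients of the elements of $\cA$ span $\R^2$ at every point.}
Otherwise $\partial_u\psi(x_0)=0$ for some $x_0$, some $u\ne0$ and all $\psi\in\cA$. Then $\xi=\Delta^{-1}\partial_u\delta_{x_0}$ annihilates $\cC$. It is analytic outside $x_0$, and near $x_0$ it is a nonzero multiple of $u\cdot(x-x_0)/|x-x_0|^2$ plus an analytic function.

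Let $f\in\cA$ vanish to order $10$ at $x_0$. Then $M_f^*\xi$ is of class $C^3$, is analytic outside $x_0$, and annihilates $\cC$. By Proposition \ref{alg} it is zero. With $S$ as in \eqref{stress}, this gives $\operatorname{div}(S\nabla f)=0$ outside $x_0$.

Choose a regular point $x\ne x_0$ with $S(x)\ne0$. The functionals $f\mapsto\partial_1^j\operatorname{div}(S\nabla f)(x)$, $j\ge0$, have distinct orders and vanish on a subspace of finite codimension in $\cA$. This contradicts regularity.

\emph{Step 2: smoothing.}
By Step 1 and compactness, there are $f_1,\dots,f_r\in\cA$ such that $\sum_iX_{f_i}^2$ is elliptic. Put $\mathcal L=\sum_iM_{f_i}^2$, and let $\overline\cC$ be the closure of $\cC$ in $H$.

The operator $M_f$ is the sum of the skew-adjoint operator $X_f$ and an operator that gains one derivative. So $M_f$ generates a group on $H$, and $M_f^2$ is a bounded perturbation of $X_f^2$. For $|s|$ below a constant depending only on $f$, the series for $e^{sM_f}$ converges on every trigonometric polynomial. Hence the group preserves $\overline\cC$. So does its Gaussian average $e^{tM_f^2}$, and by Trotter's formula so does $e^{t\mathcal L}$.

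Let $\xi\in H$ be orthogonal to $\cC$. Then $\xi_t=e^{t\mathcal L^*}\xi$ is also orthogonal to $\cC$. The operator $\mathcal L^*$ is built from Fourier multipliers and multiplications by trigonometric polynomials. So conjugation by $e^{t|D|}$ changes it by $O(t)$ as an operator from $H^1$ to $H^{-1}$. For small $t$, ellipticity and the $L^2$ energy estimate therefore give $\|e^{t|D|}\xi_t\|\le C\|\xi\|$. Thus $\xi_t$ is real analytic, and $\xi_t=0$ by Proposition \ref{alg}. Letting $t\to0$, we conclude that $\xi=0$. \qed

\end{document}
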